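\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def \kbar {\overline{k}}
\def \O {\mathcal{O}}
\def \PP {\mathbb{P}}
\def \QQ {\mathbb{Q}}
\newcommand{\dg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}
\title[Integral points of bounded degree]{Integral points of bounded degree on complements of ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levin conjectured that the complement of $r$ ample divisors on a projective variety, at most $m$ of which pass through any point, has finitely many integral points of degree at most $d$ whenever $r>2dm$. We prove this for $r>2dm+32m^2(m-1)$, that is, up to an additive term independent of $d$. Nothing is assumed about the classes of the divisors or about their common components. With the same constant, we extend Wirsing's approximation theorem to such divisors, and we prove that integral points of degree at most $d$ are not Zariski dense when the divisors only have positive Iitaka dimension.
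\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $S$ be a finite set of places of $k$ that includes the archimedean ones. By Siegel's theorem, a nonsingular affine curve over $k$ with $r>2$ points at infinity has only finitely many $S$-integral points. Levin \cite{Lev16} determined what happens when the points range over all extensions of degree at most $d$. There are infinitely many such points, after enlarging $k$ and $S$, exactly when some map to $\PP^1$ of degree at most $d$ sends the points at infinity into $\{0,\infty\}$. No such map exists if $r>2d$. This gives the following form of Siegel's theorem, first deduced in \cite{Lev09} from an inequality of Vojta \cite{V92}.

\begin{theorem}[Vojta, Levin]
\label{curves}
A nonsingular affine curve over $k$ with more than $2d$ points at infinity has only finitely many $S$-integral points of degree at most $d$ over $k$.
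\end{theorem}

We study the extension of this theorem to varieties of any dimension. Say that effective divisors $D_1,\ldots,D_r$ \emph{meet at most $m$ at a time} if any $m+1$ of them have empty intersection. They may share components, and may even coincide. Write $\kappa$ for the Iitaka dimension. Levin proposed the following in \cite[\S 5.2]{Lev09}, as part of his General Siegel-type Conjectures.

\begin{conjecture}[Levin]
\label{conj}
Let $X$ be a projective variety over $k$. Let $D=D_1+\cdots+D_r$, where the $D_i$ are effective Cartier divisors over $k$ meeting at most $m$ at a time. Let $R$ be a set of $(D,S)$-integral points of degree at most $d$ over $k$. Suppose that $r>2dm$.
\begin{enumerate}
\item If $\kappa(D_i)>0$ for all $i$, then $R$ is not Zariski dense in $X$.
\item If $D_i$ is ample for all $i$, then $R$ is finite.
\end{enumerate}
\end{conjecture}

The number $2dm$ cannot be lowered (Example \ref{exsharp}). Our main result proves the conjecture up to an additive term which does not depend on $d$, on $X$, or on the classes of the divisors.

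\begin{theorem}
\label{main}
Both parts of Conjecture \ref{conj} hold if
\[
r>2dm+32m^2(m-1).
\]
\end{theorem}

The finiteness statement comes from an approximation theorem. Let $m_{D,S}$ denote the proximity function of $D$ and $h_D$ its height.

\begin{theorem}
\label{wirsing}
Let $D_1,\ldots,D_r$ be ample effective Cartier divisors on a projective variety $X$, all defined over $k$, meeting at most $m$ at a time. Let $d$ be a positive integer and let $\epsilon>0$. Then
\[
\sum_{i=1}^r\frac{m_{D_i,S}(P)}{h_{D_i}(P)}\leq 2dm+32m^2(m-1)+\epsilon
\]
for all but finitely many $P\in X(\kbar)\setminus\bigcup_i\Supp D_i$ with $[k(P):k]\leq d$.
\end{theorem}

For $m=1$ the right side is $2d+\epsilon$, and we recover Wirsing's theorem \cite{Wir} together with Theorem \ref{curves}. If the dimension is bounded, there is also an asymptotically sharp statement which is uniform in $m$.

\begin{theorem}
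\label{uniform}
For every $\eta>0$ there is a constant $c(\eta)$ with the following property. If $d\geq c(\eta)(\dim X)^2$, then Theorems \ref{main} and \ref{wirsing} hold with $(2+\eta)dm$ in place of $2dm+32m^2(m-1)$.
\end{theorem}

Levin \cite{Lev09} proved Conjecture \ref{conj}(b) for $r>2d^2m\dim X$. For divisors in general position on an $n$-dimensional variety this is $r>2d^2n^2$, whereas Theorem \ref{main} requires $r>2dn+32n^2(n-1)$. Sharper results have been obtained under two kinds of extra hypothesis.

The first is that the divisors intersect properly. Autissier \cite{Aut11} showed that $2n$ such ample divisors force the degeneracy of rational integral points when $n\geq2$. Proper intersection is lost on restriction to a subvariety, so this does not give finiteness; see the survey in \cite[\S 1]{HL}.

The second is a restriction on the classes of the divisors. For rational points and ample divisors in general position, Noguchi and Winkelmann \cite[Th.~9.7.6]{NW} proved finiteness when $r\geq 2n+\rho$, where $\rho$ is the rank of the group generated by the $D_i$ in the N\'eron--Severi group. Here $\rho$ may be as large as $r$. For numerically proportional divisors, Levin \cite{Lev14} proved an inequality like Theorem \ref{wirsing} with a constant quadratic in $d$. Ru and Wang \cite{RW} recently obtained the sharp Nochka inequality for divisors linearly equivalent to multiples of one ample divisor. Combined with the passage to symmetric powers in \cite{Lev14}, it gives the constant $2dm$ in that case. For other classes their inequality involves Seshadri constants, which can be arbitrarily small.

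Our theorems need neither hypothesis. They do fall short of the full conjecture: we are unable to remove the additive term, and when $d$ is small compared with $m$, in particular when $d=1$, earlier bounds for finiteness are better.

The proof has an arithmetic part and a geometric part. In Section \ref{sarith} we attach to a point of degree $d$ a rational vector of traces and apply the Subspace Theorem to it. The result is an inequality on $X$ itself, rather than on a symmetric power. It is an analogue in degree $d$ of the inequalities of McKinnon--Roth \cite{MR} and Ru--Vojta \cite{RV}, and it uses the filtration method of Faltings--W\"ustholz \cite{FW} and Corvaja--Zannier \cite{CZ}. Only the fraction $1/d$ of sections that vanish least enters this inequality. For large $d$ we therefore need volumes only to first order, where they depend on the common components of the $D_i$.

Section \ref{sproof} contains the geometric part. Its key step, Lemma \ref{count}, bounds the degrees of these common components by an intersection computation on a blow-up of $X\times\PP^1$. The computation is of the kind used for test configurations (see \cite{BHJ}). We then balance the divisors by a fixed point argument, in the spirit of the weights of Levin \cite{Lev09} and Autissier \cite{Aut09}. Examples and questions are collected in Section \ref{sopen}.

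\section{Definitions}

Varieties are geometrically irreducible, and all varieties, divisors and sections are defined over $k$. Let $M_k$ be the set of places of $k$. For $v\in M_k$ put $\|x\|_v=|x|_v^{[k_v:\QQ_v]/[k:\QQ]}$, where $|\cdot|_v$ extends a standard absolute value of $\QQ$, and extend $\|\cdot\|_v$ to $\kbar_v$. We refer to \cite{BG,V87} for absolute logarithmic heights and for Weil functions $\lambda_{D,v}$.

Let $D$ be a Cartier divisor on a projective variety $X$ and let $P\in X(\kbar)\setminus\Supp D$ have degree $e$ over $k$. Write $P_{v,1},\ldots,P_{v,e}\in X(\kbar_v)$ for the images of $P$ under the $k$-embeddings $k(P)\to\kbar_v$. The proximity function is
\[
m_{D,S}(P)=\frac1e\sum_{v\in S}\sum_{a=1}^e\lambda_{D,v}(P_{v,a}).
\]
It is unchanged if $k$ is replaced by a finite extension and $S$ by the set of places above it. If $D$ is effective, then $-O(1)\leq m_{D,S}\leq h_D+O(1)$.

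\begin{definition}
Let $D$ be effective. A set $R\subset X(\kbar)\setminus\Supp D$ is \emph{$(D,S)$-integral} if there are constants $c_v$, almost all zero, such that $\lambda_{D,v}(P_{v,a})\leq c_v$ for all $P\in R$, all $v\notin S$, and all $a$.
\end{definition}

Integrality is preserved by pull-back. If $R$ is $(D,S)$-integral and $f$ is regular on $X\setminus\Supp D$, then some nonzero constant multiple of $f$ takes $S$-integral values on $R$.

By a \emph{valuation} on $X$ we mean a real valuation $w$ of $k(X)$ that is trivial on $k$. The trivial valuation is allowed. For a $\QQ$-Cartier divisor $D$ on a projective model of $X$, the number $w(D)$ is defined using a local equation at the center of $w$. For a section $g$ of a line bundle we put $w(g)=w(\operatorname{div} g)$.

\begin{definition}
Let $L$ be a big $\QQ$-divisor on a nonsingular projective variety $X$ and let $w$ be a valuation. For $t$ such that $tL$ is integral and has a section, put
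\[
p^t_{w}(s)=\frac{\codim\{g\in H^0(X,tL)\mid w(g)\geq ts\}}{h^0(X,tL)}.
\]
Let $p_w(s)=\limsup p_w^t(s)$, where $t\to\infty$ through the factorials. Define
\[
\beta_d(L,w)=\sup_{\tau\geq0}\left(\tau-d\int_0^\tau p_w(s)\,ds\right).
\]
\end{definition}

Clearly $\beta_d(L,w)\geq0$, and $\beta_d(L,cw)=c\beta_d(L,w)$ for $c>0$.

We recall two inequalities from \cite[\S\S 1.6, 2.2]{Laz}. Let $A$ and $B$ be nef $\QQ$-divisors on a projective variety of dimension $n$. Siu's inequality states that
\begin{equation}
\label{siu}
\vol(A-B)\geq A^n-nA^{n-1}B.
\end{equation}
Here $\vol(E)$ is the limit of $n!\,h^0(tE)/t^n$ over sufficiently divisible $t$ \cite[\S 11.4]{Laz}. If $A$ is also big, the Khovanskii--Teissier inequalities give
\begin{equation}
\label{KT}
\frac{A^{n-j}B^j}{A^n}\leq\left(\frac{A^{n-1}B}{A^n}\right)^j,\qquad 1\leq j\leq n.
\end{equation}
Finally, for divisors $D$ and $E$ on a nonsingular variety, $D\wedge E$ denotes their coefficientwise minimum.

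\section{The Subspace Theorem and points of bounded degree}
\label{sarith}

We use the Subspace Theorem in its form for $S$-integral vectors \cite[\S 7.2]{BG}.

\begin{theorem}[Schmidt, Schlickewei]
\label{subspace}
Let $q\geq2$ and $\epsilon>0$. For each $v\in S$, let $\ell_{v,1},\ldots,\ell_{v,q}$ be linearly independent linear forms in $q$ variables over $k$. Then the nonzero $x\in\O_{k,S}^q$ with
\[
\sum_{v\in S}\sum_{i=1}^q\log\|\ell_{v,i}(x)\|_v\leq-\epsilon h(x),
\]
where $h(x)$ is the projective height, lie in finitely many hyperplanes of $k^q$.
\end{theorem}

We also need a consequence of Minkowski's theorems.

\begin{lemma}
\label{mink}
Let $K/k$ be an extension of degree $e$. For each $v\in M_k$ and each $k$-embedding $\sigma:K\to\kbar_v$, let $c_{v,\sigma}$ be a real number depending only on the place of $K$ induced by $\sigma$. Assume that almost all $c_{v,\sigma}$ are zero and that $c_{v,\sigma}\in\log\|\sigma K^*\|_v$ for $v\notin S$. There is a constant $C=C(k,S,e)$ such that if
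\[
\sum_{v,\sigma}c_{v,\sigma}\geq C(1+\log|\disc K|),
\]
then $K$ has a $k$-basis $\xi_1,\ldots,\xi_e$ with $\log\|\sigma\xi_j\|_v\leq c_{v,\sigma}$ for all $j,v,\sigma$.
\end{lemma}

\begin{proof}
The successive minima of $\O_K$, for the maximum of the absolute values of the conjugates, are all at least $1$. By Minkowski's second theorem, $\O_K$ contains a $k$-basis $\omega_1,\ldots,\omega_e$ of $K$ whose conjugates are all $O(|\disc K|^{1/2})$. It therefore suffices to find one $\xi\neq0$ satisfying the inequalities after each archimedean $c_{v,\sigma}$ has been lowered by $O(1+\log|\disc K|)$, and to take $\xi_j=\xi\omega_j$.

The conditions at the finite places define a fractional ideal of $K$ whose norm has logarithm $-[k:\QQ]\sum_{v\nmid\infty}\sum_\sigma c_{v,\sigma}+O(1)$. The remaining conditions define a symmetric convex body in $K\otimes\mathbb{R}$ whose volume has logarithm $[k:\QQ]\sum_{v\mid\infty}\sum_\sigma c_{v,\sigma}+O(1)$. If $C$ is large, Minkowski's first theorem supplies $\xi$.
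\end{proof}

The next theorem is the arithmetic input for our results.

\begin{theorem}
\label{arith}
Let $X$ be a nonsingular projective variety of positive dimension and let $h\geq1$ be a height attached to a very ample divisor. Let $R\subset X(\kbar)$ be a Zariski dense set of points of degree at most $d$. Then there are a sequence $P_\nu\in R$ with $h(P_\nu)\to\infty$ and a finite family $W$ of valuations on $X$ with the following properties.
\begin{enumerate}
\item For every divisor $D$, the limit $\hat h(D)=\lim h_D(P_\nu)/h(P_\nu)$ exists, and
\[
\lim\frac{m_{D,S}(P_\nu)}{h(P_\nu)}=\sum_{w\in W}w(D).
\]
If $D$ is big, then $\hat h(D)>0$.
\item For every big and semiample $\QQ$-divisor $L$,
\[
\sum_{w\in W}\beta_d(L,w)\leq\hat h(L).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
There are only countably many closed subsets of $X_{\kbar}$. So we may choose a sequence $P_\nu\in R$, all of the same degree $e\leq d$, with only finitely many terms in any proper closed subset. By Northcott's theorem, $h(P_\nu)\to\infty$. We write $P=P_\nu$, $K=k(P)$ and $H=eh(P)$, and we use $o(1)$ for quantities tending to $0$ as $\nu\to\infty$.

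For $f\in k(X)^*$ and $v\in S$, the numbers $\log\|f(P_{v,a})\|_v/H$ are defined and bounded for large $\nu$, since $h(f(P))=O(h(P))$. By a diagonal argument we may assume that all the limits $\hat h(D)$ and
\[
w_{v,a}(f)=-\lim\frac{\log\|f(P_{v,a})\|_v}{H},\qquad v\in S,\quad 1\leq a\leq e,
\]
exist. Since $H\to\infty$, each $w_{v,a}$ is a valuation, even when $v$ is archimedean. We may also assume that, for $v\in S$, the partition of $\{1,\ldots,e\}$ according to the induced place of $K$ does not depend on $\nu$. Then $w_{v,a}$ depends only on the part containing $a$. Let $W$ be the family of all $w_{v,a}$.

Write a divisor $D$ as a difference of base point free divisors. This gives rational functions $f_{ij}$ with $\lambda_{D,v}=\max_i\min_j\log\|f_{ij}\|_v+O(1)$ and $w(D)=\max_i\min_j(-w(f_{ij}))$ for every $w$. The formula in (a) follows. A multiple of a big divisor is linearly equivalent to the sum of an ample and an effective divisor, so $\hat h(D)>0$ for big $D$.

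Suppose that (b) fails. Use $e\leq d$ and Fatou's lemma to choose $\eta>0$ and numbers $\tau_{v,a}\geq0$, depending only on $w_{v,a}$, such that
\begin{equation}
\label{excess}
\sum_{v\in S}\sum_{a=1}^e\left(\tau_{v,a}-e\int_0^{\tau_{v,a}}p^t_{w_{v,a}}(s)\,ds\right)\geq\hat h(L)+\eta
\end{equation}
for all large factorials $t$. The field $K$ is generated over $\QQ$ by an element of height $O(H)$, namely a suitable linear combination of a generator of $k$ and the affine coordinates of $P$. Hence $C(1+\log|\disc K|)\leq C_0H$, where $C$ is the constant of Lemma \ref{mink} and $C_0$ does not depend on $\nu$ or $t$. Fix $t$ so large that \eqref{excess} holds, $tL$ is base point free, and $t\eta\geq C_0+2e$.

Let $g_1,\ldots,g_q$ be a basis of $V=H^0(X,tL)$. Trivialize the fiber of $\O(tL)$ at $P$ over $K$, so that $g(P)\in K$ for $g\in V$. For $v\in M_k$, let $\sigma_{v,a}$ be the embedding giving $P_{v,a}$, and put $A_{v,a}=\max_i\log\|\sigma_{v,a}g_i(P)\|_v$. Since $tL$ is base point free,
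\begin{align}
\sum_{v\in M_k}\sum_a A_{v,a}&=(t\hat h(L)+o(1))H,\label{glob}\\
\log\|\sigma_{v,a}g(P)\|_v&=A_{v,a}-(w_{v,a}(g)+o(1))H\label{loc}
\end{align}
for each $v\in S$ and each fixed nonzero $g\in V$. Define
\[
c_{v,a}=\begin{cases}-A_{v,a}&\text{if }v\notin S,\\
-A_{v,a}+t\tau_{v,a}H+\rho&\text{if }v\in S,\end{cases}
\]
where $\rho=\rho_\nu$ is chosen so that $\sum c_{v,a}=C_0H$. By \eqref{glob},
\begin{equation}
\label{rho}
e|S|\rho=\Big(t\hat h(L)-t\sum_{v,a}\tau_{v,a}+C_0+o(1)\Big)H.
\end{equation}
Let $\xi_1,\ldots,\xi_e$ be the basis given by Lemma \ref{mink}. For a fixed $\mathbf{n}=(n_1,\ldots,n_e)\in\mathbb{Z}^e$, define a $k$-linear form $x=x_{\nu,\mathbf{n}}$ on $V$ by
\[
x(g)=\Tr_{K/k}\big((n_1\xi_1+\cdots+n_e\xi_e)\,g(P)\big).
\]
Its coordinates $x(g_i)$ lie in $\O_{k,S}$. For $v\in S$, \eqref{loc} gives
\begin{equation}
\label{xbound}
\log\|x(g)\|_v\leq\rho+(y_v(g)+o(1))H,\qquad
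y_v(g)=\max\{0,\max_a(t\tau_{v,a}-w_{v,a}(g))\}.
\end{equation}

For $u\geq0$ the set $\{g\in V\mid y_v(g)\leq u\}$ is an intersection of $e$ subspaces, and its codimension is at most $q\sum_ap^t_{w_{v,a}}(\tau_{v,a}-u/t)$. Choose a basis $g_{v,1},\ldots,g_{v,q}$ of $V$ adapted to this filtration. Integrating over $u$ gives
\[
\sum_{i=1}^qy_v(g_{v,i})\leq qt\sum_a\int_0^{\tau_{v,a}}p^t_{w_{v,a}}(s)\,ds.
\]
Combining this with \eqref{excess}, \eqref{rho} and \eqref{xbound}, we find that for large $\nu$,
\[
\sum_{v\in S}\sum_{i=1}^q\log\|x(g_{v,i})\|_v\leq\frac qe\,(C_0-t\eta+o(1))H\leq-H.
\]
If $x\neq0$, then \eqref{xbound} also gives $h(x)\leq C_1H$ for large $\nu$, with $C_1$ independent of $\mathbf{n}$.

Apply Theorem \ref{subspace} with $\epsilon=1/C_1$. We obtain nonzero sections $G_1,\ldots,G_l\in V$, with $l\geq1$, such that for each fixed $\mathbf{n}$ and all large $\nu$,
\[
\prod_{j=1}^lx_{\nu,\mathbf{n}}(G_j)=0.
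\]
Take $\nu$ so large that this holds for all $\mathbf{n}\in\{0,\ldots,l\}^e$ and that no $G_j$ vanishes at $P$. The trace form is nondegenerate, so each factor is a nonzero linear form in $\mathbf{n}$. The product is then a nonzero polynomial of degree $l$ vanishing on $\{0,\ldots,l\}^e$, which is impossible.
\end{proof}

\section{Proof of the main theorems}
\label{sproof}

In the lemmas of this section, $X$ is a nonsingular projective variety of dimension $n$, where $1\leq n\leq m$. The divisors $D_1,\ldots,D_r$ are effective nef $\QQ$-divisors meeting at most $m$ at a time, and $\delta_1,\ldots,\delta_r\in(0,1]$ are rational numbers. We put $M=m(m-1)$, and we use repeatedly that $m(n-1)/n\leq m-1$.

Given a big and nef divisor $L$, define
\[
\dg{Z}=\frac{n\,Z\cdot L^{n-1}}{L^n},\qquad
\gamma_i=\max_{|I|\leq m}\ \sum_{j\in I}\dg{D_i\wedge D_j},
\]
where $I$ runs over subsets of $\{1,\ldots,r\}$. Thus $\dg{L}=n$ and $\gamma_i\geq\dg{D_i}$. Our first lemma shows that the numbers $\gamma_i$ control $\beta_d$.

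\begin{lemma}
\label{volume}
Let $L$ be a big and nef $\QQ$-divisor. Suppose that $\dg{D_i}\leq b$ and $\gamma_i\leq\gamma$ for all $i$, where $8(m-1)b\leq1$. Then for every valuation $w$,
\[
\beta_d(L,w)\geq\big(2-d(2\gamma+16Mb^2)\big)\sum_{j=1}^rw(D_j).
\]
\end{lemma}

\begin{proof}
We may assume that $\sum_jw(D_j)=1$. Let $I=\{j\mid w(D_j)>0\}$. The center of $w$ lies on $D_j$ for every $j\in I$, so $|I|\leq m$. Choose $i$ with $w(D_i)$ maximal, and choose a positive integer $c$ such that all $cD_j$ are integral. Pass to a nonsingular birational model on which each ideal $\O(-cD_i)+\O(-cD_j)$ becomes invertible, say equal to $\O(-cZ_j)$. We omit pull-backs from the notation.

The divisors $D_i-Z_j$ and $D_j-Z_j$ are effective with disjoint supports. No curve lies in both, so $D_i+D_j-Z_j$ is nef. Moreover, $w(Z_j)=w(D_j)$, and $Z_j$ pushes forward to $D_i\wedge D_j$. Put
\[
Z=\sum_{j\in I}Z_j,\qquad B=\sum_{j\in I}(D_i+D_j),\qquad A=B-Z.
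\]
Then $A$ and $B$ are nef, $Z$ is effective, $w(Z)=1$, and $\dg{Z}\leq\gamma$. Also $u=BL^{n-1}/L^n$ satisfies $u\leq2mb/n$.

Let $s\in[0,2]$ be rational. By \eqref{siu} and \eqref{KT},
\begin{align*}
\vol(L-sZ)&\geq(L+sA)^n-ns(L+sA)^{n-1}B\\
&\geq L^n+nsL^{n-1}A-ns(L+sB)^{n-1}B\\
&\geq L^n\Big(1-s\dg{Z}-nsu\big((1+su)^{n-1}-1\big)\Big).
\end{align*}
Since $(n-1)su\leq4(m-1)b\leq\frac12$, we have $(1+su)^{n-1}-1\leq\frac32(n-1)su$. Every section of $t(L-sZ)$ gives a section $g$ of $tL$ with $w(g)\geq ts$. Therefore
\[
p_w(s)\leq\gamma s+\tfrac32n(n-1)u^2s^2\leq\gamma s+6Mb^2s^2.
\]
By monotonicity this holds for all real $s\in[0,2]$. Now take $\tau=2$ in the definition of $\beta_d$.
\end{proof}

We thus want each $\gamma_i$ to be slightly less than $1/(2d)$. For $L=\sum\delta_iD_i$, the trivial estimate $\gamma_i\leq m\dg{D_i}$ gives $\sum\delta_i\gamma_i\leq mn$. The next lemma removes the factor $n$, at the cost of a second order term.

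\begin{lemma}
\label{count}
Let $L$ be a big $\QQ$-divisor such that $L-\sum\delta_iD_i$ is nef. If $\dg{D_i}\leq b$ for all $i$, then
\[
\sum_{i=1}^r\delta_i\gamma_i\leq m+6Mb^2\sum_{i=1}^r\delta_i.
\]
\end{lemma}

\begin{proof}
After multiplying $L$ and the $D_i$ by a common integer, we may assume that the $D_i$ are integral. If $n=1$, the terms below containing an exponent $n-2$ are to be omitted.

Let $F=X\times\{0\}\subset X\times\PP^1$. Choose a birational morphism $Y\to X\times\PP^1$, with $Y$ nonsingular and projective, on which each ideal $\O(-D_i)+\O(-F)$ becomes invertible, equal to $\O(-U_i)$. Again we omit pull-backs. The divisors
\[
N_i=D_i-U_i\qquad\text{and}\qquad F-U_i
\]
are effective with disjoint supports. A prime divisor of $Y$ lies in at most $m$ of the $U_i$, so
\begin{equation}
\label{Usum}
\sum_{i=1}^rU_i\leq mF.
\end{equation}

Each $N_i$ is nef on $F$. Indeed, let $C\subset\Supp F$ be a curve. If $C\not\subset\Supp N_i$, then $N_iC\geq0$. Otherwise $C$ is disjoint from $F-U_i$, so $U_iC=FC=0$ and $N_iC=D_iC\geq0$. Now let $\Pi$ be a product of $n$ divisors, each a nonnegative combination of the $N_i$ and of nef divisors from $X$. It follows that
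\begin{equation}
\label{pos}
0\leq E\cdot\Pi\leq mF\cdot\Pi\qquad\text{whenever }0\leq E\leq mF.
\end{equation}
Moving $F$ to a general fiber shows that $F\cdot\Pi$ is the intersection number on $X$ obtained by replacing each $N_i$ with $D_i$. In particular, put
\[
N=L-\sum_i\delta_iU_i=\Big(L-\sum_i\delta_iD_i\Big)+\sum_i\delta_iN_i.
\]
Then \eqref{Usum} and \eqref{pos} give
\begin{equation}
\label{upper}
\sum_{j=1}^rU_jN^n\leq mL^n.
\end{equation}

To bound the left side from below, we use the identity
\begin{equation}
\label{mixed}
-U_iU_jA^{n-1}=(D_i\wedge D_j)A^{n-1},
\end{equation}
valid for every divisor $A$ on $X$. Both sides are polynomial in $A$, so it suffices to treat very ample $A$. Cutting by $n-1$ general members of $|A|$ reduces to the case where $X$ is a curve. Consider a point of $X$ with local parameter $x$, at which $D_i$ and $D_j$ have multiplicities $\mu_i$ and $\mu_j$, and let $z$ be the coordinate on $\PP^1$. Its contribution to $-U_iU_j$ is the local intersection number of general members of the ideals $(x^{\mu_i},z)$ and $(x^{\mu_j},z)$. This number is $\min(\mu_i,\mu_j)$, which proves \eqref{mixed}.

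For each $i$, choose a set $I_i$ attaining the maximum in the definition of $\gamma_i$. Fix $j$, let $T=\{i\mid j\in I_i\}$, and put
\[
D_T=\sum_{i\in T}\delta_iD_i,\quad L'=L-D_T,\quad U'=\sum_{i\notin T}\delta_iU_i,\quad N'=L'-U'.
\]
Then $L'$ is nef, $0\leq U'\leq mF$, and $N'$ is an allowed factor in \eqref{pos}. Also $N=N'+\sum_{i\in T}\delta_iN_i$. Discarding nonnegative terms, we obtain
\begin{equation}
\label{step1}
U_jN^n\geq n\sum_{i\in T}\delta_iU_jN_iN'^{\,n-1}\geq-n\sum_{i\in T}\delta_iU_iU_jN'^{\,n-1}.
\end{equation}
Next,
\[
-U_iU_jN'^{\,n-1}=-U_iU_jL'^{\,n-1}+\sum_{l=0}^{n-2}U'\cdot U_iU_jN'^{\,l}L'^{\,n-2-l}.
\]
In the last sum, expand $U_iU_j=D_iD_j+N_iN_j-D_iN_j-N_iD_j$ and apply \eqref{pos} with $E=U'$. Each summand is at least $-2mD_iD_jL'^{\,n-2}$, and hence at least $-2mD_iD_jL^{n-2}$. With \eqref{mixed}, this gives
\begin{equation}
\label{step2}
-U_iU_jN'^{\,n-1}\geq(D_i\wedge D_j)L'^{\,n-1}-2(n-1)mD_iD_jL^{n-2}.
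\end{equation}
Finally, the divisor $Z=\sum_{i\in T}\delta_i(D_i\wedge D_j)$ on $X$ satisfies $0\leq Z\leq mD_j$, because a prime divisor lies in at most $m$ of the $D_i$. Hence
\begin{equation}
\label{step3}
ZL^{n-1}-ZL'^{\,n-1}=\sum_{l=0}^{n-2}ZD_TL^lL'^{\,n-2-l}\leq(n-1)mD_jD_TL^{n-2}.
\end{equation}
Together, \eqref{step1}, \eqref{step2} and \eqref{step3} yield
\[
\frac{U_jN^n}{L^n}\geq\sum_{i\in T}\delta_i\left(\dg{D_i\wedge D_j}-3n(n-1)m\frac{D_iD_jL^{n-2}}{L^n}\right).
\]
By \eqref{KT},
\[
\frac{D_iD_jL^{n-2}}{L^n}\leq\frac{(D_i+D_j)^2L^{n-2}}{2L^n}\leq\frac{2b^2}{n^2},
\]
so the subtracted term is at most $6(m-1)b^2$. Summing over $j$ and using \eqref{upper} and $|I_i|\leq m$, we conclude that
\[
m\geq\sum_{i=1}^r\delta_i\sum_{j\in I_i}\big(\dg{D_i\wedge D_j}-6(m-1)b^2\big)\geq\sum_{i=1}^r\delta_i(\gamma_i-6Mb^2).\qedhere
\]
\end{proof}

The following definition collects the numerical conditions under which the two lemmas fit together. Here $n_0$ is an upper bound for the dimension.

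\begin{definition}
A number $\Lambda>0$ is \emph{sufficient} for $(d,m,n_0)$ if there are $\alpha>0$ and $\theta\geq1$ such that, with $b=\alpha/\theta$,
\begin{equation}
\label{suff}
8(m-1)b\leq1,\qquad 2\alpha+16Mb^2\leq\frac1d,\qquad
\alpha':=\frac{m+(\theta-1)n_0}{\Lambda}+6Mb^2<\alpha.
\end{equation}
\end{definition}

\begin{lemma}
\label{numbers}
Every $\Lambda>2dm+32m^2(m-1)$ is sufficient. For each $\eta>0$ there is $c(\eta)$ such that, if $d\geq c(\eta)n_0^2$, then every $\Lambda\geq(2+\eta)dm$ is sufficient.
\end{lemma}

\begin{proof}
For the first statement take $\theta=1$ and $\alpha=b=1/(2d+8M)$. The first condition is clear. The other two follow from
\[
2\alpha+16M\alpha^2=\frac{d+8M}{(d+4M)^2}\leq\frac1d,\qquad
\alpha-6M\alpha^2=\frac{2d+2M}{(2d+8M)^2}\geq\frac1{2d+32M}.
\]

For the second, choose $\zeta>0$ with $(1+\zeta)(2+\zeta)<2+\eta$. Take $\theta=1+\zeta m/n_0$ and $\alpha=1/((2+\zeta)d)$. Then $mb\leq n_0/(\zeta d)$. If $d\geq cn_0^2$, it follows that $mb\leq1/(\zeta c)$ and $dMb^2\leq1/(\zeta^2c)$. We also have
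\[
2d\alpha=\frac2{2+\zeta}<1,\qquad
d\,\frac{m+(\theta-1)n_0}{\Lambda}\leq\frac{1+\zeta}{2+\eta}<\frac1{2+\zeta}=d\alpha.
\]
So \eqref{suff} holds once $c$ is large in terms of $\eta$.
\end{proof}

Fix a sufficient number $\Lambda$ and corresponding $\alpha,\theta,b,\alpha'$. Given real weights $a_i\geq0$ and a big and nef $\mathbb{R}$-divisor $L$, form $\dg{a_iD_i}$ and $\gamma_i$ for the divisors $a_1D_1,\ldots,a_rD_r$. These numbers are continuous in the weights and in $L$. We call the weights \emph{balanced for $L$} if
\[
\gamma_i\leq\alpha'\qquad\text{and}\qquad\dg{a_iD_i}\leq\alpha'/\theta\qquad\text{for all }i.
\]
Let $\Delta=\{a\in\mathbb{R}_{\geq0}^r\mid\sum a_i=1\}$.

\begin{lemma}
\label{weights}
Suppose that $n\leq n_0$, that $\sum\delta_i=\Lambda$, and that $\sum D_i$ is big. For every $\epsilon>0$ there is $a\in\Delta$ which is balanced for $L=\sum(\delta_ia_i+\epsilon)D_i$.
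\end{lemma}

\begin{proof}
The divisor $L$ is big for every $a\in\Delta$, so the functions
\[
\Gamma_i(a)=\max\big\{\min(\gamma_i,\alpha),\ \theta\dg{a_iD_i}\big\}
\]
are continuous on $\Delta$. They are nonnegative, and $\Gamma_i(a)=0$ if $a_i=0$. Hence each $a\in\Delta$ lies in the closed set $\{\Gamma_i=\max_j\Gamma_j\}$ for some $i$ with $a_i>0$. By the Knaster--Kuratowski--Mazurkiewicz lemma, these $r$ closed sets have a common point $a$. At this point all the $\Gamma_i$ take the same value $g$.

Note that $\sum\delta_i\dg{a_iD_i}\leq\dg{L}=n$. If $g>\alpha$, then $\theta\dg{a_iD_i}=g$ for all $i$. This gives
\[
g\leq\frac{\theta n}{\Lambda}\leq\frac{m+(\theta-1)n_0}{\Lambda}<\alpha,
\]
a contradiction. So $g\leq\alpha$, and $\dg{a_iD_i}\leq b$ for all $i$.

Since $\gamma_i\geq\dg{a_iD_i}$, we have $g\leq\gamma_i+(\theta-1)\dg{a_iD_i}$. Lemma \ref{count} extends to real weights by continuity, and it gives
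\[
\Lambda g\leq m+6Mb^2\Lambda+(\theta-1)n\leq\Lambda\alpha'.
\]
Thus $g\leq\alpha'<\alpha$, which means that $a$ is balanced.
\end{proof}

\begin{lemma}
\label{final}
Suppose that the $D_i$ are semiample, that $L=\sum\delta_ia_iD_i$ is big, and that the weights $a_i$ are balanced for $L$. Let $R$ be a set of points of degree at most $d$, outside the supports of the $D_i$, on which
\[
m_{D_i,S}\geq\delta_ih_{D_i}-O(1),\qquad i=1,\ldots,r.
\]
Then $R$ is not Zariski dense in $X$.
\end{lemma}

\begin{proof}
Since $\alpha'<\alpha$, we may perturb the $a_i$ to positive rational numbers so that $\dg{a_iD_i}\leq b$ and $\gamma_i<\alpha$ for all $i$. By Lemma \ref{volume} and \eqref{suff}, there is $c>1$ such that $\beta_d(L,w)\geq c\sum a_iw(D_i)$ for every valuation $w$. If $R$ were dense, Theorem \ref{arith} would give
\[
\hat h(L)\geq c\sum_ia_i\sum_{w\in W}w(D_i)\geq c\sum_ia_i\delta_i\hat h(D_i)=c\,\hat h(L).
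\]
This is impossible, because $\hat h(L)>0$.
\end{proof}

We now prove Theorems \ref{main} and \ref{wirsing}. Let $n_0$ be the dimension of the variety in their statements. We use only that every number greater than $\Lambda_0=2dm+32m^2(m-1)$ is sufficient. By Lemma \ref{numbers}, the same proofs with $\Lambda_0=(2+\eta)dm$ give Theorem \ref{uniform}.

\begin{proof}[Proof of Theorem \ref{wirsing}]
Suppose that the inequality fails on an infinite sequence of points. By Northcott's theorem, each $h_{D_i}$ tends to infinity along it. Passing to a subsequence, we may assume that each ratio $m_{D_i,S}/h_{D_i}$ converges to a limit in $[0,1]$. These limits have sum greater than $\Lambda_0$. Discard the divisors for which the limit is $0$. For the others, choose positive rational numbers $\delta_i$ smaller than the limits, with $\Lambda=\sum\delta_i>\Lambda_0$. We obtain an infinite set $R$ on which $m_{D_i,S}\geq\delta_ih_{D_i}$ for all $i$.

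After extending $k$, let $X_0$ be a positive-dimensional geometrically irreducible component of the Zariski closure of $R$. It is not contained in the support of any $D_i$. More than $m$ divisors remain, they are ample, and any $m+1$ of them have empty intersection. Hence $\dim X_0\leq m$. Replace $X$ by a desingularization of $X_0$, and replace $R$ by the lifts of those of its points over which the desingularization is an isomorphism. Now $R$ is Zariski dense and each $D_i$ is big and semiample.

The divisor $\sum\delta_ia_iD_i$ is therefore big for every $a\in\Delta$. Let the parameter in Lemma \ref{weights} tend to $0$ and take a limit point of the resulting weights. By continuity, it is balanced for $\sum\delta_ia_iD_i$. This contradicts Lemma \ref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On a set of $(D,S)$-integral points we have $m_{D_i,S}=h_{D_i}+O(1)$. So part (b) follows from Theorem \ref{wirsing} and Northcott's theorem.

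For part (a), suppose that $R$ is Zariski dense. We may assume that $X$ is nonsingular. Since $\kappa(D_i)>0$, there is a nonconstant rational function $f_i$ with poles only on $\Supp D_i$. After scaling, $f_i$ takes $S$-integral values on $R$.

For each nonempty $J\subset\{1,\ldots,r\}$, let $X_J$ be a desingularization of the closure of the image of $(f_i)_{i\in J}:X\dashrightarrow(\PP^1)^J$. On $X_J$ we have the base point free divisors $D_{J,i}=f_i^*(\infty)$, $i\in J$, whose sum is big. They meet at most $m$ at a time. Indeed, some projective model of $X$ surjects onto $X_J$, and on it $f_i^{-1}(\infty)$ lies over $\Supp D_i$. Also $\dim X_J\leq m$, because a transcendence basis chosen from the $f_i$ maps $X_J$ onto a power of $\PP^1$, so that its members have a common pole. The set $R$ gives a Zariski dense set of points of degree at most $d$ on $X_J$, on which $m_{D_{J,i},S}=h_{D_{J,i}}+O(1)$.

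Take all $\delta_i=1$ and $\Lambda=r$. By Lemma \ref{final}, it suffices to find a set $J$ and positive weights $a_i$, $i\in J$, which are balanced on $X_J$ for $\sum_{i\in J}a_iD_{J,i}$.

Changing notation, let $X=X_{\{1,\ldots,r\}}$, $n=\dim X$ and $D_i=f_i^*(\infty)$. We choose this desingularization so that it maps to every $X_J$. Let $a(\epsilon)\in\Delta$ be given by Lemma \ref{weights}, and let $\epsilon\to0$ along a sequence for which $a(\epsilon)$ converges to some $a\in\Delta$. Put $J=\{i\mid a_i>0\}$ and $n'=\dim X_J$, and let $\pi:X\to X_J$ be the projection. With $c_i=a_i(\epsilon)+\epsilon$, write
\[
L=\sum_{i=1}^rc_iD_i=\pi^*A+Q,\qquad A=\sum_{i\in J}c_iD_{J,i},\qquad Q=\sum_{i\notin J}c_iD_i.
\]

Since $D_i^2=0$, the number $L^n$ is a sum of terms $n!\prod_{i\in B}(c_iD_i)$ over subsets $B$ with $n$ elements. Such a term is positive if $(f_i)_{i\in B}$ is a transcendence basis of $k(X)$, and is zero otherwise. For a basis we have $|B\cap J|\leq n'$. If the inequality is strict, then by the exchange property some element of $B\setminus J$ can be replaced by an element of $J\setminus B$ to give another basis. The old term is negligible compared with the new one, since $c_i\to0$ exactly when $i\notin J$. Therefore
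\[
L^n=(1+o(1))\binom n{n'}(\pi^*A)^{n'}Q^{n-n'}.
\]
For an effective $\mathbb{R}$-divisor $Z$ on $X_J$, the projection formula now gives
\[
\frac{n\,\pi^*Z\cdot L^{n-1}}{L^n}\geq\frac{n\binom{n-1}{n'-1}\pi^*Z\cdot(\pi^*A)^{n'-1}Q^{n-n'}}{L^n}=(1+o(1))\frac{n'\,Z\cdot A^{n'-1}}{A^{n'}}.
\]
Apply this to $Z=a_i(\epsilon)D_{J,i}\wedge a_j(\epsilon)D_{J,j}$ for $i,j\in J$, noting that
\[
\pi^*Z\leq a_i(\epsilon)D_i\wedge a_j(\epsilon)D_j.
\]
The divisors $A$ converge to the big divisor $\sum_{i\in J}a_iD_{J,i}$. Since $a(\epsilon)$ is balanced for $L$, the limiting weights $(a_i)_{i\in J}$ are balanced on $X_J$, as required.
\end{proof}

\section{Some examples and open questions}
\label{sopen}

The standard construction by pulling back units (see \cite{Lev09,Lev16}) shows that the term $2dm$ in our theorems is best possible, even for divisors in general position.

\begin{example}
\label{exsharp}
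Let $m\geq2$, and choose $2d$ distinct rational points on a line $\ell\subset\PP^m$. Through each of them take $m$ general hyperplanes. The resulting $2dm$ hyperplanes are in general position, so they meet at most $m$ at a time. For $m=1$, take the $2d$ points themselves. Let $\phi:\ell\to\PP^1$ be a map of degree $d$ with zeros at $d$ of the points and poles at the other $d$. If $\O_{k,S}^*$ is infinite, then $\phi^{-1}(\O_{k,S}^*)$ is an infinite set of integral points of degree at most $d$. Along this set, the sum in Theorem \ref{wirsing} tends to $2dm$.
\end{example}

Our additive term comes from the second order terms in Lemmas \ref{volume} and \ref{count}. The next example shows that the one in Lemma \ref{count} cannot simply be dropped.

\begin{example}
Let $X$ be the blow-up of $\PP^2$ at the three coordinate points. Its toric boundary is a hexagon of $(-1)$-curves $E_i$, $i\in\mathbb{Z}/6\mathbb{Z}$. The six divisors $D_i=E_i+E_{i+1}$ are nef and meet at most $m=3$ at a time. For $L=\sum D_i$ we have $L\cdot E_i=2$ and $L^2=24$, so $\dg{E_i}=\frac16$. Taking $I=\{i-1,i,i+1\}$ gives $\gamma_i=\frac23$. Hence $\sum\gamma_i=4>m$.
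\end{example}

In this example $r$ is only $2m$. It leaves open whether a finer analysis would succeed when $r$ is much larger than $m$.

\begin{question}
For fixed $m$, does Conjecture \ref{conj} hold exactly for all sufficiently large $d$?
\end{question}

More ambitiously, one may ask for the quantitative form of the conjecture in every degree.

\begin{question}
Does Theorem \ref{wirsing} hold with $2dm+\epsilon$ on the right side?
\end{question}

\end{document}
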